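\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{defi}{Definition}
\newtheorem*{namedthm*}{\namedthmname}
\newenvironment{namedthm}[1]
  {\newcommand\namedthmname{#1}\begin{namedthm*}}
  {\end{namedthm*}}
\newcommand{\F}{\mathbb F_p}
\newcommand{\Z}{\mathbb Z_p}
\newcommand{\K}{\mathbb K}
\newcommand{\m}{\mathfrak m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ov}[1]{\overline{#1}}

\begin{document}
\title{Just infinite pro-$p$ groups with an identity are linear}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every infinite finitely generated pro-$p$ group maps onto a \emph{just
infinite} one, that is, onto an infinite group whose proper continuous
quotients are finite. We prove that a just infinite pro-$p$ group is linear
over $\Z$ or over $\F[[t]]$ as soon as some non-trivial pro-$p$ word vanishes
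on it with positive probability. In particular this holds for groups with a
pro-$p$ identity, as conjectured by {\sc Zelmanov}. It follows that a just
infinite pro-$p$ group is either virtually abelian or randomly free, which
answers a question of {\sc Larsen} and {\sc Shalev} for these groups.
\vskip1ex\noindent
MSC2020: 20E18, 20D15, 20E10, 20P05, 16R10.\\
Keywords: finite $p$-groups, pro-$p$ groups, group laws, word maps,
probabilistic identities.
\end{abstract}
\maketitle

\section{Introduction}

A law places strong restrictions on a finite group. By {\sc Jones}
\cite{jones}, it holds in only finitely many non-abelian simple groups.
{\sc Fumagalli}, {\sc Leinen} and {\sc Puglisi} \cite{flp} proved that the
nonsolvable length of a finite group is smaller than the length of any of its
laws. For certain words, {\sc Bors} and {\sc Shalev} \cite{bors} had bounded the
nonsolvable length under the weaker assumption that the word map has a large
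fiber. These theorems give no information about $p$-groups, which are the
subject of this paper.

Let $\widehat F_k$ be the free pro-$p$ group on $x_1,\dots,x_k$. We call its
elements \emph{pro-$p$ words}, and those of the abstract free group
$F_k\le\widehat F_k$ \emph{ordinary words}. A pro-$p$ word $w\ne1$ is an
\emph{identity} of the pro-$p$ group $G$ if $w(\ov g)=1$ for all
$\ov g\in G^k$. It is a \emph{probabilistic identity} if the solutions of
$w(\ov g)=1$ form a set of positive Haar measure in $G^k$. Equivalently, the
proportion of solutions is bounded away from zero in the finite quotients of
$G$.

Large finite $p$-groups with a fixed identity and a fixed number of generators
accumulate at infinite pro-$p$ groups with the same identity, and these have
just infinite quotients. One therefore wants to know which just infinite groups
can occur. {\sc Zelmanov} \cite{zel} showed that they are never periodic, a
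theorem which contains the solution of the restricted Burnside problem for
$p$-groups. Besides virtually abelian groups, there are examples among the
groups of $2\times2$ matrices over $\F[[t]]$, by work of {\sc Zubkov}
\cite{zubkov} and of {\sc Ben-Ezra} and {\sc Zelmanov} \cite{bz}. In his
programme for a theory of pro-$p$ groups parallel to that of PI-algebras (see
the survey \cite{zelsurvey}), {\sc Zelmanov} proposed the following
counterpart of {\sc Kaplansky}'s theorem on primitive PI-algebras.

\begin{namedthm}{Conjecture}
A just infinite pro-$p$ group with an identity is linear.
\end{namedthm}

Our first theorem proves this conjecture.

\begin{namedthm}{Theorem A}
Let $G$ be a just infinite pro-$p$ group which satisfies a non-trivial pro-$p$
identity. Then $G$ is isomorphic to a closed subgroup of $\GL_n(\Z)$ or of
$\GL_n(\F[[t]])$, for some $n$.
\end{namedthm}

For finite groups this has the following meaning.

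\begin{namedthm}{Corollary}
Let $\mathcal C$ be an infinite set of pairwise non-isomorphic $d$-generator
finite $p$-groups with a common identity. Then, for some $n$, there is an
infinite closed subgroup of $\GL_n(\Z)$ or of $\GL_n(\F[[t]])$ each of whose
finite quotients is a quotient of a member of $\mathcal C$.
\end{namedthm}

Our second theorem concerns ordinary words. A profinite group is
\emph{randomly free} if, for every $k$, almost every $k$-tuple of its elements
freely generates an abstract free group. This happens precisely when no
ordinary word is a probabilistic identity. The property was established by
{\sc Ab\'ert} \cite{abert} for weakly branch groups, by {\sc Szegedy}
\cite{szegedy} for the Nottingham group, and by {\sc Larsen} and {\sc Shalev}
\cite{ls} for the profinite completions of finitely generated linear groups
which are not virtually solvable. Compact linear groups and some further
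classes of pro-$p$ groups are treated in \cite{kotvw}. The next result needs
neither an action on a tree nor a linear representation as a hypothesis.

\begin{namedthm}{Theorem B}
A just infinite pro-$p$ group is either virtually abelian or randomly free.
Hence an infinite finitely generated pro-$p$ group is randomly free unless
one of its open subgroups maps onto $\Z$.
\end{namedthm}

For instance, the Galois group of every infinite $p$-class field tower of a
number field is randomly free, since its open subgroups have finite
abelianizations.

Both theorems will be deduced from the main result of the paper.

\begin{namedthm}{Theorem C}
Let $G$ be a just infinite pro-$p$ group, and suppose that some non-trivial
pro-$p$ word is a probabilistic identity of $G$. Then $G$ is isomorphic to a
closed subgroup of $\GL_n(\Z)$ or of $\GL_n(\F[[t]])$, for some $n$.
\end{namedthm}

The proof takes place in an infinite quotient $R$ of the completed group
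algebra $\F[[G]]$, chosen so that $G$ satisfies in $R$ a power series relation
of the least possible order. Differentiating this relation in the sense of
{\sc Fox}, we find that all conjugates of an element $z\in G$ close to $1$ can
be expressed in $R$ through a fixed finite number of them. A dimension count
then leaves two possibilities. Either $\F[[G]]$ has an infinite quotient with a
Capelli identity, and $G$ is linear over $\F[[t]]$. Or the lower central series
of $G$ converges to $1$ very rapidly in $R$, and the $p^n$-th powers in $G$
produce a representation over $\Z$ as $n\to\infty$.

In the second case we use {\sc Zelmanov}'s nilpotency theorem for Lie algebras.
The way in which we exploit powers there is in the spirit of {\sc Chai}'s
rigidity theorem \cite{chai} and of {\sc Ardakov}'s work on Iwasawa algebras
\cite{ardakov}. The proof gives no bound for the degree $n$.

Theorem B bears on a question from \cite{ls}; see \cite{pv} for its current
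state.

\begin{namedthm}{Problem}
Suppose that an ordinary word is a probabilistic identity of a finitely
generated profinite group. Does the group satisfy a law?
\end{namedthm}

By Theorem B the answer is yes for just infinite pro-$p$ groups. We do not
settle the general case.

\section{Preliminaries on group algebras and words}

In this section $G$ is a finitely generated pro-$p$ group. Its subgroups of
finite index are open. Subgroups of $G$, including commutator and power
subgroups, are understood to be closed. We write $\gamma_j=\gamma_j(G)$ for the
terms of the lower central series, and
$$K_n=\prod_{jp^a\ge p^n}\gamma_j^{\,p^a}$$
for the $p^n$-th dimension subgroup. The $K_n$ form a basis of open
neighbourhoods of $1$, and $K_n^p\le K_{n+1}$.

Let $\Lambda=\F[[G]]$, with augmentation ideal $\mathfrak a$. A
\emph{quotient} of $\Lambda$ is its factor algebra $R$ by a proper closed
two-sided ideal. It is a local ring whose maximal ideal $\m$ is the image of
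$\mathfrak a$, and the powers of $\m$ form a basis of open neighbourhoods of
$0$. For $K\trianglelefteq G$, let $J(K)$ be the closed ideal of $R$ generated
by $K-1$. We have $J(\gamma_j)\subseteq\m^j$ and $J(K_n)\subseteq\m^{p^n}$. All
of this can be found in \cite{ddms}.

We identify $\F[[\widehat F_k]]$ with the algebra of power series in the
non-commuting variables $X_i=x_i-1$. The \emph{order} of a non-zero series $f$
is the least degree of its monomials. For $\ov g\in G^k$, the value
$f(\ov g)\in R$ is obtained by substituting $g_i-1$ for $X_i$.

\begin{lemma}\label{translate}
Let $Y\subseteq G^k$ be a closed set of positive measure, and let $t\ge1$.
There is an open normal subgroup $U$ of $G$ such that, for all
$\ov u_1,\dots,\ov u_t\in U^k$, some $\ov g\in G^k$ satisfies
$\ov u_1\ov g,\dots,\ov u_t\ov g\in Y$.
\end{lemma}

\begin{proof}
The measure of $U^kY$ tends to that of $Y$ as $U$ shrinks. So for suitable $U$
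the set $Y$ has relative measure greater than $1-1/t$ in some coset of $U^k$.
The $t$ translates $\ov u_j^{\,-1}Y$ have a common point in this coset.
\end{proof}

We need a standard consequence of {\sc Hall}'s collection formula (see
\cite[Theorem 2.4]{fgj}). If $A$ and $B$ are normal subgroups of a pro-$p$
group, then
\begin{equation}\label{hall}
[A^{p^a},B]\equiv[A,B]^{p^a}\quad\text{modulo}\quad
\prod_{i=1}^a\,[B,{}_{p^i}A]^{p^{a-i}},
\end{equation}
where $[B,{}_jA]=[B,A,\dots,A]$ with $j$ entries $A$.

\begin{lemma}\label{commute}
If $0\le c\le n$, then $[K_n,K_n]\le K_{n+c}\,\gamma_{p^{n-c}}$.
\end{lemma}

\begin{proof}
Let $jp^a\ge p^n$. By \eqref{hall}, the group $[\gamma_j^{p^a},K_n]$ lies in
the product of the groups $[K_n,{}_{p^i}\gamma_j]^{p^{a-i}}$ for $0\le i\le a$.
If $a-i\ge c$, such a factor lies in $K_{n+c}$. Otherwise $jp^i>p^{n-c}$, and
the factor lies in $\gamma_{p^{n-c}}$.
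\end{proof}

{\sc Zelmanov}'s theorem \cite[Theorem 1.1]{zel} reads as follows. \emph{Let a
Lie algebra over a field be generated by a finite set and satisfy a non-trivial
polynomial identity. If the generators and all commutators in the generators
are ad-nilpotent, then the algebra is nilpotent.} We use it only through the
next lemma. The linearization in its proof follows {\sc Wilson} and
{\sc Zelmanov} \cite{wz}.

\begin{lemma}\label{nonnil}
Suppose that $G$ has a probabilistic identity $w\in\widehat F_k$, and let $R$
be an infinite quotient of $\Lambda$. Then there exist $x\in G$ and $b\ge1$
such that $(x-1)^t\notin\m^{bt+1}$ for all $t\ge1$.
\end{lemma}

\begin{proof}
Let $n$ be the order of $w-1$. The homogeneous part of degree $n$ of $w-1$ is
primitive, so it belongs to the free restricted Lie algebra on the $X_i$.
Choose a non-zero multihomogeneous component of it, say of degrees
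$n_1,\dots,n_k$. Let $\varphi$ be its full linearization, in variables $Y_{ij}$
with $1\le j\le n_i$. Distinct associative monomials have linearizations with
disjoint non-empty supports. Hence $\varphi$ is a non-zero multilinear Lie
polynomial.

Put $y_{ij}=1+Y_{ij}$. In $w-1$, replace each $x_i$ by
$y_{i1}\cdots y_{in_i}x_i$, and take the alternating sum over the $2^n$ ways of
setting some of the $y_{ij}$ equal to $1$. The result is $\varphi+\psi$, where
each monomial of $\psi$ contains all the $Y_{ij}$ and has degree greater than
$n$. By Lemma \ref{translate} there is an open normal subgroup $U$ such that,
whenever the $y_{ij}$ are given values in $U$, the $x_i$ can be given values in
$G$ for which all $2^n$ summands vanish. Therefore
\begin{equation}\label{lie}
\varphi(y_{ij}-1)\in\m^{1+\sum d_{ij}}\qquad
\text{for all }y_{ij}\in U\cap\gamma_{d_{ij}}.
\end{equation}

Let $\Gamma=\bigoplus_j\m^j/\m^{j+1}$. Let $L$ be the Lie subalgebra of
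$\Gamma$ generated by the classes in $\m/\m^2$ of the elements $g-1$, where $g$
runs through a finite generating set of $G$. A commutator of length $b$ in
these generators is the class in $\m^b/\m^{b+1}$ of $x-1$, where
$x\in\gamma_b$ is the corresponding group commutator. If the lemma is false,
then all these commutators are nilpotent elements of $\Gamma$.

Regard $\Gamma$ as an abelian Lie algebra on which $L$ acts by right
multiplication. The semidirect sum $\Gamma\rtimes L$ is generated by
$1\in\Gamma$ and the generators of $L$, and all commutators in these elements
are ad-nilpotent. Since $\gamma_j\le U$ for large $j$, some term of the lower
central series of $L$ satisfies $\varphi=0$, by \eqref{lie}. So $L$ satisfies a
non-trivial identity, and so does its abelian extension $\Gamma\rtimes L$. By
{\sc Zelmanov}'s theorem, $\Gamma\rtimes L$ is nilpotent. Then $\Gamma$ is
finite, and so is $R$, a contradiction.
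\end{proof}

The \emph{Capelli polynomial} of rank $D$ is
$$c_D=\sum_{\sigma\in\mathrm{Sym}(D)}\mathrm{sgn}(\sigma)\,
a_{\sigma(1)}b_1a_{\sigma(2)}b_2\cdots b_{D-1}a_{\sigma(D)}.$$

\begin{lemma}\label{capelli}
Let $I$ be a two-sided ideal of codimension less than $D^r$ in the tensor power
$E^{\otimes r}$ of an $\F$-algebra $E$. Then $e_1\otimes\dots\otimes e_r\in I$
for all values $e_1,\dots,e_r$ of $c_D$ in $E$.
\end{lemma}

\begin{proof}
Let $a_{i1},\dots,a_{iD}$ be the alternating arguments in $e_i$. Some
non-trivial linear combination of the $D^r$ tensors
$a_{1j_1}\otimes\dots\otimes a_{rj_r}$ lies in $I$. Fix $(j_1,\dots,j_r)$ with
non-zero coefficient. Let $T_i(a)$ be obtained from the expression for $e_i$ by
replacing the argument $a_{ij_i}$ with $a$. Then $T_i(a_{ij_i})=e_i$, and
$T_i(a_{ij})=0$ for $j\ne j_i$. Each $T_i$ is a sum of maps $a\mapsto uau'$, so
$T_1\otimes\dots\otimes T_r$ preserves $I$. It sends our linear combination to
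a non-zero multiple of $e_1\otimes\dots\otimes e_r$.
\end{proof}

We close this section with two facts about valuations.

\begin{defi}
Let $S$ be a commutative subring of a ring $\mathbf R$, with the same identity.
A \emph{gauge} is a map $\nu\colon S\to[0,\infty]$ such that
\begin{enumerate}
\item[(i)] $\nu(0)=\infty$, $\nu(1)=0$ and $\nu(ss')\ge\nu(s)+\nu(s')$;
\item[(ii)] $\nu(s)\ge\min_i\nu(s_i)$ whenever $s,s_1,\dots,s_l\in S$ and
$s\in\mathbf Rs_1+\dots+\mathbf Rs_l$.
\end{enumerate}
It is \emph{homogeneous} if always $\nu(s^m)=m\nu(s)$, and
\emph{multiplicative} if always $\nu(ss')=\nu(s)+\nu(s')$.
\end{defi}

The following is the usual proof that a Berkovich spectrum is non-empty
\cite[Theorem 1.2.1]{berk}, with condition (ii) carried along.

\begin{lemma}\label{gauge}
Let $\nu_0$ be a gauge, and put $\nu_1(s)=\lim_m\nu_0(s^m)/m$. Then $\nu_1$ is
a homogeneous gauge and $\nu_1\ge\nu_0$. If $\nu_1(s_0)<\infty$, then there is
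a multiplicative gauge $\nu\ge\nu_1$ with $\nu(s_0)=\nu_1(s_0)$.
\end{lemma}

\begin{proof}
By superadditivity the limit exists and is the supremum. Homogeneity and (i)
are clear. Let $s\in\sum_{i=1}^l\mathbf Rs_i$. As $S$ is commutative, $s^m$
lies in the left ideal generated by the monomials of degree $m$ in the $s_i$.
Given $0\le\theta<\min_i\nu_1(s_i)$, choose $e$ with $\nu_0(s_i^e)\ge e\theta$
for all $i$. Then $\nu_0(s^m)\ge(m-le)\theta$, whence $\nu_1(s)\ge\theta$. This
proves (ii).

For a homogeneous gauge $\nu$ and $a\in S$ with $\nu(a)<\infty$, put
$$\nu_a(s)=\lim_m\big(\nu(sa^m)-m\nu(a)\big).$$
The sequence is non-decreasing. Hence $\nu_a$ is a homogeneous gauge with
$\nu_a\ge\nu$ and $\nu_a(sa)=\nu_a(s)+\nu(a)$. Consider the set of homogeneous
gauges $\nu\ge\nu_1$ such that $\nu(ss_0)=\nu(s)+\nu_1(s_0)$ for all $s$. It
contains $(\nu_1)_{s_0}$, and it is closed under suprema of chains and under
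the operations $\nu\mapsto\nu_a$. A maximal member satisfies $\nu=\nu_a$
whenever $\nu(a)<\infty$, and is therefore multiplicative.
\end{proof}

The second fact is a simple case of {\sc Kaplansky}'s approximation theorem
\cite{kap}.

\begin{lemma}\label{separate}
Let $\K$ be a field with a real valuation $\nu$. Let $B$ be a compact subgroup
of $\K^\times$, and let $y\in\K\setminus B$ satisfy $\nu(y)\ge0$. There are
$b_1,\dots,b_l\in B$ such that $P(T)=\prod_j(T-b_j)$ satisfies
$$\nu(P(b))\ge\nu(P(y))+1\qquad\text{for all }b\in B.$$
\end{lemma}

\begin{proof}
Note that $\nu$ vanishes on $B$. Choose $b^*\in B$ for which
$\delta=\nu(y-b^*)$ is maximal; thus $0\le\delta<\infty$. Let
$b_1=1,b_2,\dots,b_l$ be a transversal to the open subgroup
$B_1=\{b\in B\mid\nu(b-1)\ge\delta+1\}$, and put
$\kappa=\sum_{j\ge2}\nu(b_j-1)$. The function $\nu(b-1)$ is constant on every
non-trivial coset of $B_1$. So, for $b\in B$, one of the numbers $\nu(b-b_j)$
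is at least $\delta+1$, and the others add up to $\kappa$. On the other hand,
$\nu(y-b_j)\le\delta$, and hence $\nu(y-b_j)\le\nu(b^*-b_j)$, for all $j$. It
follows that $\nu(P(y))\le\delta+\kappa$.
\end{proof}

\section{Just infinite algebras and strategy of the proof}\label{sec:strategy}

From now on $G$ is a just infinite pro-$p$ group. Its Frattini subgroup is
non-trivial, hence open, so $G$ is finitely generated. Moreover, $G$ embeds in
the group of units of every infinite quotient of $\Lambda$.

A quotient of $\Lambda$ is \emph{just infinite} if it is infinite and its
non-zero closed ideals are open. Every infinite quotient maps onto a just
infinite one, by Zorn's lemma. Indeed, suppose that the union of a chain of
closed ideals has a closure containing $\mathfrak a^j$. Then
$\mathfrak a^j\subseteq I+\mathfrak a^{j+1}$ for some member $I$, and so
$\mathfrak a^j\subseteq I$.

The next lemma is a profinite form of a known fact about just infinite
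PI-algebras (compare \cite{fs}).

\begin{lemma}\label{pi}
If an infinite quotient of $\Lambda$ satisfies a polynomial identity, then $G$
is isomorphic to a closed subgroup of $\GL_n(\F[[t]])$ for some $n$.
\end{lemma}

\begin{proof}
We may assume that the quotient $R$ is just infinite. Then $R$ is prime,
because the closures of non-zero ideals contain powers of $\m$, and $\m$ is not
nilpotent. In a prime PI-ring every non-zero ideal contains a non-zero central
element \cite{rowen}. Let $t\in\m$ be such an element. It is not a zero divisor,
and $R/tR$ is finite. So $R$ is a free $\F[[t]]$-module of finite rank, on
which $G$ acts faithfully and continuously.
\end{proof}

{\bf In the rest of the proof of Theorem C, the group $G$ has a probabilistic
identity $w\in\widehat F_k$.} Consider the pairs $(R,f)$, where $R$ is an
infinite quotient of $\Lambda$, where $0\ne f\in\F[[\widehat F_k]]$, and where
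$$Y=\{\ov y\in G^k\mid f(\ov y)=0\text{ in }R\}$$
has positive measure. One such pair is $(\Lambda,w-1)$. We fix a pair for which
the order of $f$ is minimal, and we may take $R$ to be just infinite.

The minimality will be used only in the following proposition. In Section
\ref{sec:reduction} we apply its case $d=2$, in order to see what happens when
Lemma \ref{pi} is not available. In Section \ref{sec:main} we apply it with
large $d$, in order to construct a $p$-adic representation.

Given $g_1,\dots,g_N\in G$ and a sequence $u=(i_1,\dots,i_l)$ in
$\{1,\dots,N\}$ of length $|u|=l$, we write
$$u(z)=(z^{g_{i_1}}-1)\cdots(z^{g_{i_l}}-1)\in R\qquad(z\in G).$$

\begin{prop}\label{expansion}
There exist $g_1,\dots,g_N\in G$ and open normal subgroups $U_1,U_2,\dots$ of
$G$ with the following property. Let $Z\subseteq U_t$ with $1\le|Z|\le t$, let
$a,b\in R$, and let $d\ge1$. Then there are elements $r_u\in R$ such that
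$$a(z-1)b\ \in\ \sum_{1\le|u|<d}r_u\,u(z)\ +\ \sum_{|u|=d}R\,u(z)
\qquad\text{for all }z\in Z.$$
\end{prop}

The point is that the coefficients $r_u$ are the same for all $z\in Z$.

\begin{proof}
The series $f$ has no constant term, since it takes the value $0$. Write
$f=\sum_iX_if_i$. We may assume that $f_1$ is non-zero and of smaller order
than $f$.

Let $Y'$ be the support of the restriction of the Haar measure to $Y$. By
minimality, the elements $f_1(\ov y)$ with $\ov y\in Y'$ generate a closed
ideal of $R$ which is open, say containing $\m^j$. Modulo $\m^{j+1}$ the
function $f_1$ is locally constant, and it takes finitely many values
$e_1,\dots,e_s$ on $Y'$. Each of the closed sets
$$Y_l=\{\ov y\in Y\mid f_1(\ov y)\equiv e_l \bmod\m^{j+1}\}$$
has positive measure. Choose $g_1,\dots,g_N\in G$ spanning $R/\m^{j+1}$. By
Lemma \ref{translate} there is an open normal subgroup $U_t$ such that, for
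every $Z\subseteq U_t$ with $|Z|\le t$ and every $l$, some $\ov y\in Y_l$
satisfies
\begin{equation}\label{perturb}
(z^{g_i}y_1,y_2,\dots,y_k)\in Y\qquad\text{for all }z\in Z
\text{ and }1\le i\le N.
\end{equation}

Fix such a set $Z$. In the algebra $R^Z$ of functions $Z\to R$, let
$\mathcal R$ be the closed subalgebra generated by the constants and by the
inclusion map $\mathbf z$. Put $\zeta=\mathbf z-1$ and
$\zeta_i=\mathbf z^{g_i}-1$. Let $\mathcal J$ be the closed ideal of
$\mathcal R$ generated by $\zeta$. Then $\mathcal R=R+\mathcal J$, and
$\mathcal M=\m+\mathcal J$ is an ideal of codimension $1$ whose powers tend to
$0$. The right module
$$V=\mathcal J/\,\ov{\mathcal M\mathcal J}$$
equals $vR$, where $v$ is the class of $\zeta$. The class of $\zeta_i$ is
$vg_i$.

Take $\ov y\in Y_l$ as in \eqref{perturb}, and let
$\ov y'=(\mathbf z^{g_i}y_1,y_2,\dots,y_k)$. In $\mathcal R$ we have
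$$0=f(\ov y')-f(\ov y)=\zeta_i\,y_1f_1(\ov y)
+\sum_{h=1}^k(y_h'-1)\big(f_h(\ov y')-f_h(\ov y)\big).$$
The last sum lies in $\mathcal M\mathcal J$. Hence $vg_iy_1f_1(\ov y)=0$ for
all $i$. Since the $g_iy_1$ span $R/\m^{j+1}$, it follows that $e_l$
annihilates $V/V\m^{j+1}$. This holds for every $l$. Therefore
$V\m^j=V\m^{j+1}$, and so $V\m^j=0$.

Thus $V$ is spanned by the $vg_i$. By Nakayama's lemma for profinite modules,
$$\mathcal J=\sum_{i=1}^N\mathcal R\zeta_i\qquad\text{and}\qquad
\mathcal R=R+\sum_{i=1}^N\mathcal R\zeta_i.$$
Substitute the second equation $d-1$ times into the first. Apply the result to
$a\zeta b\in\mathcal J$, and evaluate at $z\in Z$.
\end{proof}

\begin{lemma}\label{growth}
We have $(\dim R/\m^M)^{1/M}\to1$ as $M\to\infty$.
\end{lemma}

\begin{proof}
Choose $1\ne z\in U_1\cap K_n$. The closed ideal $J$ generated by $z-1$ is open
and lies in $\m^{p^n}$. Proposition \ref{expansion} with $d=1$ gives
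$J=\sum_{|u|=1}R\,u(z)$, and hence $J^e=\sum_{|u|=e}R\,u(z)$. So
$\dim J^e/J^{e+1}\le N^e\dim R/J$. With $e=\lceil M/p^n\rceil$ we obtain
$$\dim R/\m^M\le\dim R/J^e\le eN^e\dim R/J.$$
The upper limit in question is thus at most $N^{1/p^n}$, and $n$ is arbitrary.
\end{proof}

\section{Proof of Theorem C: reduction to the case of small commutators}
\label{sec:reduction}

We keep the algebra $R$ and the notation of Proposition \ref{expansion}. The
inclusion $J(\gamma_m)^e\subseteq\m^{me}$ is automatic. We show now that it can
be improved by an arbitrary factor, unless $G$ is already linear in
characteristic $p$.

\begin{prop}\label{small}
Suppose that no infinite quotient of $\Lambda$ satisfies a polynomial identity.
Then for every integer $C\ge1$ there exists $m_0$ such that
$$J(\gamma_m)^e\subseteq\m^{Cme}\qquad\text{for all }m,e\ge m_0.$$
\end{prop}

\begin{proof}
Let $D=N^2+1$. By hypothesis, the closed ideal of $\Lambda$ generated by the
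values of $c_D$ is open. So it contains $\mathfrak a^j$ for some $j\ge1$. By
Lemma \ref{growth} we can choose $r$ so large that
$$D^r>\beta^2,\qquad\text{where}\quad M=4Cjr\quad\text{and}\quad
\beta=N^r\dim R/\m^M.$$
We claim that
\begin{equation}\label{step}
J([K,{}_jG])^r\subseteq\m^MJ(K)^r
\end{equation}
for every normal subgroup $K$ of $G$ with $K\le U_{r(\beta+1)}$ and
$J(K)\subseteq\m^M$.

We may assume that $K\ne1$, so that $K$ and $J=J(K)$ are open. Let
$\mathcal L$ be the $\F$-space of maps $K^r\to J^r/\m^MJ^r$ spanned by the maps
\begin{equation}\label{maps}
(z_1,\dots,z_r)\longmapsto a_0(z_1-1)a_1\cdots(z_r-1)a_r\qquad(a_i\in R).
\end{equation}
Since $J^{r+1}\subseteq\m^MJ^r$, each factor $(z_i-1)a_i$ matters only modulo
$J^2$. In particular, the members of $\mathcal L$ are homomorphisms in each
variable. They may be viewed as multilinear maps on the finite right
$\Lambda$-module $W=K/\Phi(K)$.

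We show firstly that $\dim\mathcal L\le\beta$. Otherwise there are $\beta+1$
points of $K^r$ on which the restriction of $\mathcal L$ has dimension greater
than $\beta$. Let $Z$ be the set of their coordinates. Apply Proposition
\ref{expansion} with $d=2$ to the factor $(z_r-1)a_r$ in \eqref{maps}, and
absorb the resulting coefficients into $a_{r-1}$. Continue in this way from
right to left. On the chosen points, \eqref{maps} then agrees with a sum of
maps
$$(z_1,\dots,z_r)\longmapsto a\,(z_1^{g_{i_1}}-1)\cdots(z_r^{g_{i_r}}-1),$$
where $a\in R$ matters only modulo $\m^M$. These maps span a space of dimension
at most $\beta$, a contradiction.

The space $\mathcal L$ is invariant under each substitution $z_i\mapsto z_i^g$
with $g\in G$. Let $E$ be the finite quotient of $\Lambda$ which acts
faithfully on $W$. Then $E^{\otimes r}$ acts on $\mathcal L$ by
$$\big((\lambda_1\otimes\dots\otimes\lambda_r)\phi\big)(w_1,\dots,w_r)
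=\phi(w_1\lambda_1,\dots,w_r\lambda_r).$$
The kernel of this action has codimension at most $\beta^2<D^r$. By Lemma
\ref{capelli} and the choice of $j$, it contains the image of every tensor
$\lambda_1\otimes\dots\otimes\lambda_r$ with all $\lambda_i\in\mathfrak a^j$.
The image of $[K,{}_jG]$ in $W$ is $W\mathfrak a^j$. So the maps \eqref{maps}
vanish whenever all $z_i$ lie in $[K,{}_jG]$, and this is \eqref{step}.

There is $m_1$ such that \eqref{step} applies to $K=\gamma_m$ for all
$m\ge m_1$. By induction, $J(\gamma_{m_1+ij})^r\subseteq\m^{iM}$. If
$m\ge2(m_1+j)$, then $i=\lfloor(m-m_1)/j\rfloor\ge m/2j$, and hence
$J(\gamma_m)^r\subseteq\m^{2Cmr}$. The proposition follows, because
$\lfloor e/r\rfloor\ge e/2r$ for $e\ge r$.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}

It remains to construct the representation over $\Z$.

\begin{proof}[Proof of Theorem C]
If $G$ is virtually abelian, then it has an open subgroup isomorphic to a
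finite power of $\Z$, and an induced representation shows that $G$ is linear
over $\Z$. So assume that $G$ is not virtually abelian. Then an open normal
subgroup $H$ of $G$ has trivial centre, and all the subgroups $\gamma_m(H)$ are
open. By Lemma \ref{pi} we may also assume that the conclusion of Proposition
\ref{small} holds.

Put $R_n=R/J([K_n,K_n])$, and let $v_n(a)\in[0,\infty]$ be the supremum of the
integers $j$ with $a\in\m^jR_n$. The image $A_n$ of $K_n$ in $R_n$ is a finite
abelian $p$-group of units, normalized by $G$. It spans a commutative
subalgebra $S_n$. Fix a non-principal ultrafilter $\mathcal U$ on $\mathbb N$,
and let
$$A\subseteq S\subseteq\mathbf R$$
be the ultraproducts of the $A_n\subseteq S_n\subseteq R_n$. The group $A$ is a
module over the abstract group ring $\Z[G]$. The formula
$$\nu_0(s)=\lim_{\mathcal U}\,v_n(s_n)/p^n$$
defines a gauge on $S$, and $\nu_0(y-1)\ge1$ for all $y\in A$. With $\nu_1$ as
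in Lemma \ref{gauge}, put $\omega(y)=\nu_1(y-1)$ for $y\in A$. Then
\begin{equation}\label{omega}
\omega(yy')\ge\min\{\omega(y),\omega(y')\}\qquad\text{and}\qquad
\omega(y^p)=p\,\omega(y).
\end{equation}

\vskip1ex
{\bf Step 1.} \emph{There is $x\in G$ such that $y=(x^{p^n})_n\in A$ satisfies
$\omega(y)<\infty$.}
\vskip1ex

Take $x$ and $b$ from Lemma \ref{nonnil}. Let $t\ge1$ and $C=2bt+1$, and assume
that $\nu_0((y-1)^t)>C$. Choose $c$ with $p^c\ge C$. By Lemma \ref{commute},
$$(x-1)^{tp^n}\in\m^{Cp^n}+J(\gamma_{p^{n-c}})$$
for infinitely many $n$. If $n$ and $e$ are large, then the $e$-th powers of
both ideals on the right lie in $\m^{Cep^n}$, by Proposition \ref{small}. Hence
$(x-1)^{2etp^n}\in\m^{Cep^n}$, contrary to the choice of $x$ and $b$. Therefore
$\nu_0((y-1)^t)\le2bt+1$ for all $t$, and $\omega(y)\le2b$.

\vskip1ex
Now let $\nu\ge\nu_1$ be any multiplicative gauge. It induces a valuation on
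the field of fractions of $S/\nu^{-1}(\infty)$. Let $\K$ be the completion of
this field, and let $\chi\colon S\to\K$ be the natural map. It sends $A$ into
the group $\{a\in\K\mid\nu(a-1)\ge1\}$, which is a torsion-free $\Z$-module
because $\K$ has characteristic $p$. On $A$ the map $\chi$ is $\Z$-linear,
since $\nu(y^{p^e}-1)\ge p^e$ for all $y\in A$. For $y\in A$, let $B(y)$ be the
$\Z$-module generated by $\chi(y^{g_1}),\dots,\chi(y^{g_N})$. It is a compact
subgroup of $\chi(A)$.

\vskip1ex
{\bf Step 2.} \emph{We have $\chi(y^g)\in B(y)$ for all $y\in A$ and $g\in G$.}
\vskip1ex

Assume the contrary. Lemma \ref{separate} gives a polynomial over $\K$ whose
roots lie in $\chi(A)$. Lifting its roots, we obtain a polynomial
$P(T)=\sum_{a=0}^lT^as_a$ over $S$ such that $\theta=\nu(P(y^g))$ is finite and
\begin{equation}\label{peak}
\nu(P(y'))\ge\theta+1\qquad\text{for all }y'\in A\text{ with }
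\chi(y')\in B(y).
\end{equation}
Fix an integer $d\ge\theta+1$, and represent $y$ by elements $z_n\in K_n$. For
large $n$ we have $K_n\le U_{l+1}$. So Proposition \ref{expansion} applies to
the set $Z=\{z_n^a\mid0\le a\le l\}$ and to the expression $g^{-1}(z-1)g$.
Multiply out the products $u(z)$ with $|u|<d$, and pass to the ultraproduct. As
$A$ is abelian, we obtain finitely many elements $r_h\in\mathbf R$ and products
$y_h$ of the elements $y^{g_1},\dots,y^{g_N}$ such that
$$(y^g)^a\ \in\ \sum_hr_h\,y_h^{\,a}\ +\ \sum_{|u|=d}\mathbf R\,u(y^a)
\qquad\text{for }0\le a\le l.$$
Here $r_h$ and $y_h$ do not depend on $a$. Multiplying by $s_a$ on the right
and summing, we get
$$P(y^g)\ \in\ \sum_h\mathbf R\,P(y_h)\ +\
\sum_{a=0}^l\ \sum_{|u|=d}\mathbf R\,u(y^a)s_a.$$
We have $\nu(P(y_h))\ge\theta+1$ by \eqref{peak}, and $\nu(u(y^a)s_a)\ge d$.
Property (ii) of a gauge now yields $\theta\ge\theta+1$, which is absurd.

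\vskip1ex
{\bf Step 3.} \emph{Either $G$ is linear over $\Z$, or there is an open normal
subgroup $H$ of $G$ such that $\omega([y,h])=\infty$ for all $y\in A$ and
$h\in H$.}
\vskip1ex

Fix $\nu$ as above and $y\in A$. Let $A_y$ be the $\Z[G]$-submodule of $A$
generated by $y$. By Step 2, $\chi(A_y)\le B(y)$. Consider the $\Z$-linear map
$$A_y\longrightarrow B(y)^N,\qquad
y'\longmapsto\big(\chi({y'}^{g_1}),\dots,\chi({y'}^{g_N})\big).$$
By Step 2 applied to $y'$, its kernel $Q$ consists of the elements $y'$ with
$\chi({y'}^g)=1$ for all $g\in G$. Hence $Q$ is $G$-invariant, and $G$ acts on
$A_y/Q$, which is a free $\Z$-module of rank at most $N^2$. This representation
is continuous, because the subgroups of finite index in $G$ are open. If its
image is infinite, then it is faithful, and we are done.

Suppose that the image is finite for all $\nu$ and $y$. A finite subgroup of
$\GL_n(\Z)$ embeds in $\GL_n(\mathbb Z/p^2\mathbb Z)$, so the images have
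bounded order. Since $G$ is finitely generated, the intersection $H$ of all the
kernels is open. For $y\in A$ and $h\in H$ we have $\chi([y,h])=1$, that is,
$\nu([y,h]-1)=\infty$, for every multiplicative gauge $\nu\ge\nu_1$. Lemma
\ref{gauge} gives $\omega([y,h])=\infty$.

\vskip1ex
{\bf Step 4.} \emph{The second alternative in Step 3 does not occur.}
\vskip1ex

Assume that it does, and write $H_m=\gamma_m(H)$. Let $\tau_m$ be the infimum
of $\omega(y)$ over those $y\in A$ which are represented by a sequence of
elements $z_n\in H_m^{p^n}$. The open subgroup $H_m$ contains a $p$-power of
the element $x$ from Step 1, so $\tau_m<\infty$. On the other hand,
$g^{p^n}-1=(g-1)^{p^n}\in J(\gamma_m)^{p^n}$ for $g\in H_m$. So Proposition
\ref{small} shows that
\begin{equation}\label{superlinear}
\tau_m/m\longrightarrow\infty\qquad\text{as }m\to\infty.
\end{equation}

Fix $m\ge1$ and an integer $C>\tau_{m+1}$. Take $m_0$ from Proposition
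\ref{small}, and a power $q=p^e\ge m_0$ with $e\ge1$. By \eqref{hall},
$$H_{m+1}^{p^n}\ \le\ [H_m^{p^n},H]\ \prod_{i=1}^nH_{p^im+1}^{\,p^{n-i}},$$
and all the factors lie in $K_n$. So an element $y\in A$ represented in the
groups $H_{m+1}^{p^n}$ can be written as $y=y_0y_1\cdots y_e\,y_*$. Here $y_0$
is represented in $[K_n,H]$, each $y_i$ with $1\le i\le e$ in the $i$-th factor
of the product, and $y_*$ in the product of the factors with $i>e$. We estimate
these elements in turn.

Let $h_1,\dots,h_s$ generate $H$. Every element of $[A_n,H]$ has the form
$\prod_j[a_j,h_j]$ with $a_j\in A_n$. Hence $y_0$ is a product of $s$
commutators as in Step 3, and $\omega(y_0)=\infty$.

For $1\le i\le e$, the element $y_i^{p^i}$ is represented in
$H_{p^im+1}^{p^n}$, because $A_n$ is abelian. So
$\omega(y_i)\ge\tau_{p^im+1}/p^i$ by \eqref{omega}.

For $e<i\le n$ and $g\in H_{p^im+1}$, Proposition \ref{small} gives
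$$(g^{p^{n-i}})^q-1\in J(\gamma_{p^i})^{qp^{n-i}}\subseteq\m^{Cqp^n}.$$
The elements $a\in A_n$ with $v_n(a^q-1)\ge Cqp^n$ form a subgroup. Hence
$\nu_0(y_*^q-1)\ge Cq$, and $\omega(y_*)\ge C$.

Altogether, $\tau_{m+1}$ is at least the minimum of $C$ and of the numbers
$\tau_{p^im+1}/p^i$ for $1\le i\le e$. As $C>\tau_{m+1}$, there exists
$m'=p^im>m$ such that
$$\tau_{m'+1}/m'\le\tau_{m+1}/m.$$
This holds for every $m$. Repeating it, we find that $\tau_{m+1}/m$ is bounded
on an infinite set of integers $m$, in contradiction to \eqref{superlinear}.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $G$ be just infinite and not randomly free. There are only countably many
ordinary words, so one of them, say $w\in F_k$, is a probabilistic identity of
$G$. By Theorem C, $G$ is a compact linear group over a local field. From here
on the result is known (compare \cite{ls,kotvw}), and we recall the argument.

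The Zariski topology on $G^k$ is Noetherian. So the set of solutions of $w=1$
contains a minimal Zariski closed set $W$ of positive Haar measure. By
minimality, two distinct translates of $W$ meet in a null set. Hence $W$ has
finitely many translates, and its stabilizer in $G^k$ is open. Thus $w$
vanishes on a coset of $U^k$, for some open normal subgroup $U$ of $G$.

Let $\Delta$ be a finitely generated dense abstract subgroup of $G$. Then $w$
vanishes on a coset of $(\Delta\cap U)^k$ in $\Delta^k$. A finitely generated
linear group with such a coset identity is virtually solvab le, by
{\sc Breuillard} and {\sc Gelander} \cite{bg} (see also
\cite[Theorem 1.1]{ls}). So $G$ has a solvable open normal subgroup. The last
non-trivial term of its derived series is abelian and open in $G$.

For the second assertion, pass to a just infinite quotient. If it is virtually
abelian, then an open subgroup maps onto $\Z$. Otherwise the quotient is
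randomly free, and hence so is the group itself.
\end{proof}

\begin{proof}[Proof of Theorem A]
An identity is a probabilistic identity, so Theorem C applies.
\end{proof}

\begin{proof}[Proof of the Corollary]
Write the members of $\mathcal C$ as quotients of $\widehat F_d$. The terms
$\Phi^j(\widehat F_d)$ of the Frattini series are open. A diagonal argument
therefore gives a sequence of distinct members $P_i=\widehat F_d/N_i$ such
that, for each $j$, the subgroup $N_i\Phi^j(\widehat F_d)$ is eventually
independent of $i$. The corresponding quotients have an inverse limit $P$ with
$P/\Phi^j(P)\simeq P_i/\Phi^j(P_i)$ for each $j$ and all large $i$. So $P$
satisfies the given identity, and each of its finite quotients is a quotient of
some $P_i$. If $\Phi^j(P)=1$, then $\Phi^j(P_i)=\Phi^{j+1}(P_i)$ and hence
$P_i\simeq P$ for all large $i$, which is impossible. Thus $P$ is infinite. Now
apply Theorem A to a just infinite quotient of $P$.
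\end{proof}

\end{document}
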